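\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\wt}{\widetilde}
\newcommand{\bs}{\backslash}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\leg}[2]{\left(\tfrac{#1}{#2}\right)}

\begin{document}
\title{\bf A Doubling Integral for the Signs of Quartic Theta Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

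\section{Introduction}

In this paper we use a doubling construction to evaluate, signs included, the Fourier coefficients of the quartic theta function at an infinite family of prime indices.

Kubota \cite{Ku} defined the theta function on the $n$-fold cover of $SL_2$ as a residue of an Eisenstein series. Its coefficients are residues of Dirichlet series of Gauss sums. Patterson \cite{P1} computed them for $n=3$. For $n\ge4$, Hecke theory leaves the coefficients at primes undetermined \cite{D,KP}, and a closed formula for $n=4$ is described in \cite{CFD} as one of the central open problems on metaplectic forms. Suzuki \cite{S1,S2} computed the quartic coefficients at square indices and obtained information on the arguments of the others. Patterson \cite{P2,EP} conjectured a formula for the {\sl square} of a coefficient, and Hoffstein \cite{Ho} proved it for rational function fields. That formula says nothing about signs. As far as we know, for $n\ge4$ no coefficient at a prime index has been evaluated over a number field.

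We now state our result. Let $F$ be a number field containing $i=\sqrt{-1}$, and let $K=F(\delta)$, $\delta^2=d$, be a quadratic field extension. Fix a finite set $S$ of places of $F$, containing those above $2$ and $\infty$, with the following properties: the ring $\cO$ of $S$-integers is principal, $d\in\cO^\times$, and $\cO_K=\cO[\delta]$ is principal. Fix a character $\psi$ of $F\bs\A$ of conductor $\cO_v$ at each $v\notin S$, and put $\psi_K=\psi\circ\operatorname{Tr}$.

We write $\leg{u}{c}$ for the quartic residue symbol and $\leg uc_2$ for its square. The quartic Hilbert symbol is normalized by $(c,u)_v=\leg uv^{\val c}$ for units $u$ and $v\notin S$, and $(\,,)_S=\prod_{v\in S}(\,,)_v$. For $c\in F_S^\times$ put $|c|=\prod_{v\in S}|c|_v$, so that $|c|=\#(\cO/c)$ for $c\in\cO$. Define
$$g(\nu,c)=\sum_{u\in(\cO/c)^\times}\leg uc\prod_{v\notin S}\psi_v(\nu u/c),\qquad
\eta_v(m)=q^{-1/2}\sum_{u\bmod v}\leg uv_2\psi_v(u/m)=\pm1.$$
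Here $q$ is the cardinality of the residue field at $v\notin S$, and $m$ is a uniformizer at $v$. The corresponding objects over $K$ are $g_K$, $|\cdot|_K$, and so on.

Let $\chi$ be a Hecke character of $K$ with $\chi^2=1$, unramified outside $S$. Let $\cM_\chi$ be the finite dimensional space of functions $\Psi$ on $K_S^\times$ such that
$$\Psi(c\varepsilon)=(c,\varepsilon)_S\Psi(c),\qquad \Psi(ca^2)=\chi_S(a)(c,a^2)_S\Psi(c)\qquad(\varepsilon\in\cO_K^\times,\ a\in K_S^\times).$$
The coefficients of the quartic theta functions of $K$ are the numbers
$$\rho(\nu,\Psi)=\Res_{s=5/4}\sum_{c\in(\cO_K\smallsetminus0)/\cO_K^\times}g_K(\nu,c)\Psi(c)|c|_K^{-s}.$$
Changing $\chi$ amounts to multiplying $\nu$ by a unit, so it is enough to treat $\chi=1$.

\begin{thm}\label{main}
For each $\Psi\in\cM_1$ there is a function $\lambda$ on the finite group $F_S^\times/F_S^{\times4}$ such that, for every squarefree $m\in\cO$,
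\begin{equation}\label{formula}
\rho(m/\delta,\Psi)=\lambda(m)\,|m|^{-3/4}\,\overline{g(1,m)}\prod_{v\mid m}\Big(1+\leg dv\eta_v(m)\Big).
\end{equation}
For some $\Psi$, the function $\lambda$ is nonzero on a class containing primes that are inert in $K$. If no finite place of $S$ splits in $K$, then for every $m$ for which the product is nonzero, $\lambda(m)\neq0$ for some $\Psi$.
\end{thm}

The left side of \eqref{formula} is a single coefficient over $K$, while the Gauss sum on the right is taken over $F$. If $m$ is an inert prime, then $m/\delta$ is a prime of $K$ and the product equals $1\pm i$.

For example, take $F=\Q(i)$, $K=\Q(\zeta_8)$, $\delta=\zeta_8$, $S=\{\infty,1+i\}$ and $\psi_\infty(z)=e^{-2\pi i(z+\bar z)}$. A prime $p\equiv1\bmod(1+i)^3$ of $\Z[i]$ is inert exactly when its norm $\mathrm Np$ is $5$ modulo $8$. In that case $\eta_p(p)=-1$, by the evaluation of quadratic Gauss sums (see \cite[\S3]{DDHL}). Also, units congruent to $1$ modulo $(1+i)^7$ are fourth powers in $\Q_2(i)$. This gives the following.

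\begin{cor}
For $K=\Q(\zeta_8)$, $\Psi\in\cM_1$, and all such inert primes $p$,
$$\rho(p/\zeta_8,\Psi)=\lambda(p)\Big(1-\leg ip\Big)\,\overline{g(1,p)}\,(\mathrm Np)^{-3/4},$$
where $\lambda(p)$ depends only on $p$ modulo $(1+i)^7$. On each such class $\lambda\ne0$ for some $\Psi$.
\end{cor}

The method comes from the doubling integral of Ginzburg and Hundley \cite{GH}, which extends that of \cite{PSR}. They realize $G_2\times G_2$ as the identity component of the stabilizer of a character of a unipotent subgroup of $E_8$. A bilinear expression on $G_2$ then becomes a linear one on $E_8$, where it can be unfolded. We do the same for $SL_2\times SL_2$ in the fourfold cover of $Spin_7$. The two factors can be interchanged without moving the character, so the construction can be twisted. After twisting, the stabilizer is $SL_2(K)$, and the product of two coefficients over $F$ becomes one coefficient over $K$. This is why we obtain signs.

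The untwisted Fourier coefficient is due to Friedberg and Ginzburg \cite{FG}, who introduced it on a cover of $SO_7$ to study Patterson's conjecture. They showed that the theta representation there is attached to the orbit $(3^21)$, and they related the Whittaker coefficients of its descent to the theta function on $GL_3$. They did not identify the descent with a theta function. We take that framework from them. The untwisted case gives only products of two coefficients, as in Patterson's conjecture, and we use it as a tool. Our local relations are those of Kazhdan and Patterson \cite{KP}, organized by Weyl orbits as in Gao \cite{Ga1}.

Theorem \ref{main} falls short of a closed formula for all quartic coefficients. It treats the indices of trace zero over a subfield of index two, so it does not give the signs at primes of degree one, or over $\Q(i)$ itself. We also do not compute the finitely many values of $\lambda$.

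In section \ref{s:global} we define the Fourier coefficient and unfold its Whittaker coefficients. Section \ref{s:local} contains the unramified computations. In section \ref{s:image} we show that the Fourier coefficient produces the theta representation of $K$. The proof of theorem \ref{main} is completed in section \ref{s:res}.

\section{The Global Integral}\label{s:global}

\subsection{Notation}
Let $G$ be the split group $Spin_7$, with Borel subgroup $TN$. Its roots are $\pm e_j\pm e_k$ and $\pm e_j$, and its cocharacter lattice is $Y=\{y\in\Z^3:y_1+y_2+y_3\text{ is even}\}$. Put
$$\alpha_1=e_1-e_2,\qquad\alpha_2=e_2-e_3,\qquad\alpha_3=e_3,\qquad\beta=e_2+e_3.$$
The first three are the simple roots. Fix a Chevalley system $x_\alpha:\mathbb G_a\to U_\alpha$, and write $u_\alpha$ for the coordinates of a unipotent element $u$.

Let $\wt G$ be Matsumoto's cover of $G$ by $\mu_4\subset\C^\times$. The group $G(F)$, the unipotent subgroups, and the groups $\cK_v=G(\cO_v)$ for $v\notin S$ lift canonically. All representations are genuine. In the cover put $w_\alpha(t)=x_\alpha(t)x_{-\alpha}(-1/t)x_\alpha(t)$ and $h_\alpha(t)=w_\alpha(t)w_\alpha(-1)$. Then
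$$h_\alpha(s)h_\alpha(t)=(s,t)^{Q}h_\alpha(st),\qquad[h_\alpha(s),h_{\alpha'}(t)]=(s,t)^{\alpha^\vee\cdot\alpha'^\vee},$$
where $Q=1$ for long roots and $Q=2$ for short roots. Put $n_\alpha=4/Q$. For $v\notin S$, $|b|_v>1$ and a unit $u$, it follows that
\begin{equation}\label{iwasawa}
x_{-\alpha}(b)\in x_\alpha(1/b)h_\alpha(-1/b)\cK_v,\qquad h_\alpha(cu)\in(u,c)^Qh_\alpha(c)\cK_v.
\end{equation}

The symbol of two squares is trivial, and $-1$ is a square. Hence for $y\in Y$ there are canonical elements $y(a^2)\in\wt T$, multiplicative in $y$ and in $a$, with $\alpha^\vee(a^2)=h_\alpha(a^2)$. Those with $y\in2\Z^3$ generate a central subgroup $T^\sharp$ of $\wt T$. For the fourfold cover of $SL_2$ we use the same notation without subscripts.

\subsection{Eisenstein Series}
Let $k$ be $F$ or $K$, and let $\chi$ be a Hecke character of $k$ with $\chi^2=1$. Consider genuine functions $f$ on $\wt{SL}_2(\A_k)$, left invariant under $x(\A_k)$ and $h(k^\times)$, with
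$$f(h(a^2)g)=\chi(a)|a|^{2s}f(g).$$
Their Eisenstein series $E(f)$ have at most a simple pole at $s=5/4$. The residues form an irreducible representation $\theta_\chi$, and the $\theta_\chi$ exhaust the residual spectrum \cite[\S II.1]{KP}. On the constant term of $\theta_\chi$, and on its local Jacquet modules, $h(a^2)$ acts by $\chi(a)|a|^{3/2}$. In particular the central element $h(-1)_w$ acts by $\chi_w(i)$. We write $W_\nu$ for the $\nu$-th Whittaker coefficient, evaluated at the identity.

We will use the following consequence of class field theory:
\begin{equation}\label{kummer}
\parbox{0.86\textwidth}{If $n\mid4$, and $c\in k^\times$ is an $n$-th power at the places above $S$ and has valuation divisible by $n$ at all other places, then $c\in k^{\times n}$.}
\end{equation}
Indeed $k(c^{1/n})$ is unramified and split above $S$, and the ring of $S$-integers of $k$ is principal.

By \eqref{kummer} there is a nonzero genuine function on $T(F)T^\sharp\bs\wt T(\A)$ which is unramified outside $S$. Choose an irreducible constituent of the representation it generates, and form the Borel Eisenstein series of $\wt G$. At the point $\mathbf s=(\frac34,\frac12,\frac14)$, the numbers $n_\alpha\langle\mathbf s,\alpha^\vee\rangle$ for $\alpha>0$ are positive integers, and they equal $1$ exactly for the simple roots. Let $\Theta$ be the space of smooth vectors in the multiple residue at $\mathbf s$. Only the longest Weyl element contributes to its constant term. Put
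$$\mathbf r=(\tfrac52,\tfrac32,\tfrac12)-\mathbf s=(\tfrac74,1,\tfrac14),\qquad\omega(y(a^2))=|a|^{2\mathbf r\cdot y}\quad(y\in2\Z^3).$$
The following facts are standard; see \cite[\S\S I.2, II.1]{KP}, \cite[\S3]{FG} and \cite{Ga1,Ga2}.
\begin{itemize}
\item We have $\Theta=\Theta_S\otimes\bigotimes'_{v\notin S}\Theta_v$. For $v\notin S$ the representation $\Theta_v$ is irreducible and has a $\cK_v$-fixed vector $\xi\neq0$.
\item For $v\notin S$, the Jacquet module $J=(\Theta_v)_N$ is an irreducible $\wt T$-module whose central character extends $\omega$. We denote that character by $\omega$ too.
\item If $z\in T^\sharp$ is central in a standard Levi subgroup, then the corresponding constant terms of $\Theta$ transform under $z$ by $\omega(z)$.
\end{itemize}
Write $\Theta^S$ for the vectors fixed by all the groups $\cK_v$, $v\notin S$. Finally, put
$$\cW(\varphi)=\int_{N(F)\bs N(\A)}\varphi(u)\psi(-u_{\alpha_1}-u_{\alpha_2})\,du.$$

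\subsection{Fourier Coefficient}\label{ss:FC}
In sections \ref{s:global}--\ref{s:image} we also allow $d=1$, in which case $K=F\times F$ and $\delta=(1,-1)$.

Let $U$ be the abelian group with roots $-e_3$, $\pm e_1-e_3$, $\pm e_2-e_3$. It is the unipotent radical of a parabolic subgroup. The derived group of the Levi factor is $Spin_5$, which acts on $U$ by the vector representation. Define
$$\psi_d(u)=\psi(u_{\alpha_2}+d\,u_{-\beta}).$$
Let $H_d$ be the stabilizer of $\psi_d$ in $Spin_5$, and let $N_H=H_d\cap U_{e_1-e_2}U_{e_1}U_{e_1+e_2}$. The group $H_d$ contains the copy of $SL_2$ generated by $U_{\pm e_1}$.

The group generated by $U_{\pm e_2}$ acts on the characters of $U_{\alpha_2}U_{-e_3}U_{-\beta}$ as it does on binary quadratic forms. The character $\psi_1$ corresponds to $X^2\pm Y^2$, which factors over $\Z[i,\frac12]$. So there is an element $\gamma\in G(\Z[i,\frac12])$ which carries $(U,\psi_1,N_H)$ to
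\begin{equation}\label{standard}
U'=U_{e_3}\prod_{j=1,2}U_{e_3+e_j}U_{e_3-e_j},\qquad\psi(u_{e_3}),\qquad U_{e_1+e_2}U_{e_1-e_2}.
\end{equation}
It is a product of elements of $U_{\pm e_2}$, $U_{\pm e_3}$ and $T$, and it carries $H_1$ to the group generated by the $U_{\pm e_1\pm e_2}$. Thus $H_1\cong SL_2\times SL_2$. We choose this isomorphism so that the $SL_2$ generated by $U_{\pm e_1}$ is the diagonal.

Let $s^2=d$. The element $h_\beta(s)$ centralizes the diagonal and conjugates $(\psi_1,H_1)$ to $(\psi_d,H_d)$, while $h_\beta(-1)$ interchanges the two factors of $H_1$. Therefore
$$H_d=\Res_{K/F}SL_2,\qquad x(t)=x_{e_1}(t)\quad(t\in F).$$
The character $n\mapsto\psi(mn_{\alpha_1})$ of $N_H$ is trivial on $U_{e_1}$. Conjugating by $h_\beta(s)$ shows that it is
$$x(r)\mapsto\psi_K(\kappa mr/\delta),$$
where $\kappa\in\Z[i,\frac12]^\times$ is independent of $d$ and $m$.

The inverse image of $H_d(\A)$ in $\wt G(\A)$ is a cover of $SL_2(\A_K)$ which splits over $SL_2(K)$. At the split places it is the standard fourfold cover, since the two factors are conjugate to long root subgroups. By Moore's uniqueness theorem for reciprocity laws \cite{Mo}, it is the standard fourfold cover everywhere. We have $h(t)=h_{e_1}(t)$ for $t\in\A^\times$. For $\varphi\in\Theta$ define
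\begin{equation}\label{descent}
\cD_d\varphi(g)=\int_{U(F)\bs U(\A)}\varphi(ug)\psi_d(u)^{-1}\,du,\qquad g\in\wt{SL}_2(\A_K).
\end{equation}
This is a smooth function of uniformly moderate growth, left invariant under $SL_2(K)$.

\subsection{Main Global Result}
We first recall root exchange; see \cite[\S2.2]{GRS1} and \cite[\S7.1]{GRS2}. It involves only unipotent groups, so it applies to covers.

\begin{lem}\label{exchange}
Let $C$ be a unipotent group with a character $\psi_C$. Let $U_\alpha$ and $U_{\alpha'}$ meet $C$ trivially, normalize $C$ and fix $\psi_C$. Assume that $[U_\alpha,U_{\alpha'}]\subset C$, and that $\psi_C([x_\alpha(r),x_{\alpha'}(t)])=\psi(crt)$ with $c\ne0$. Extend $\psi_C$ in any way to $CU_\alpha$ and to $CU_{\alpha'}$. Then
$$\ell\mapsto\int\ell(x_\alpha(r)\,\cdot)\,\psi_C(x_\alpha(r))^{-1}dr$$
takes $CU_{\alpha'}$-equivariant functionals to $CU_\alpha$-equivariant ones.

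At a finite place the integrand has compact support and the map is bijective. At an archimedean place the integral converges for continuous functionals on representations of moderate growth. Globally, the adelic integral takes the Fourier coefficient along $CU_{\alpha'}$ to the one along $CU_\alpha$, and one vanishes identically only if the other does.
\end{lem}

We say that $\alpha$ is exchanged for $\alpha'$. If $v\notin S$, $c$ is a unit, and the extensions are trivial on $U_\alpha(\cO_v)$ and $U_{\alpha'}(\cO_v)$, then the local map does not change the value at $\xi$.

\begin{thm}\label{unfold}
For $m\in F^\times$ and $\varphi\in\Theta$, the coefficient $W_{\kappa m/\delta}(\cD_d\varphi)$ is equal to the iterated integral
\begin{equation}\label{triple}
\int_\A\int_\A\int_\A\cW\big(h_\beta(m)^{-1}x_{-e_3}(a)x_{-\beta}(b)x_{-e_1-e_3}(y)\varphi\big)\psi(-db)\,da\,db\,dy.
\end{equation}
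\end{thm}

\begin{proof}
We start from the Fourier coefficient along $UN_H$. Exchange $-e_1-e_3$ for $e_1+e_2$; their sum is $\alpha_2$. This leads to the group with roots
$$\alpha_1,\ e_1,\ e_1+e_2,\ e_1-e_3,\ \alpha_2,\ -e_3,\ -\beta,$$
and the character $\psi(mu_{\alpha_1}+u_{\alpha_2}+d\,u_{-\beta})$. Next exchange $-\beta$ for $e_1+e_3$, with sum $\alpha_1$. Then exchange $-e_3$ for $e_2$, with sum $\alpha_2$. At each step the other roots which arise from commutators lie in the group and are not in the support of the character.

We arrive at the group $R$ whose roots are all the positive roots except $\beta$ and $\alpha_3$, with the character $\psi(mu_{\alpha_1}+u_{\alpha_2})$. Expand along $U_\beta$. The term with index $c\ne0$ vanishes by lemma \ref{vanish}(2) below, applied at a place $v\notin S$ where $c$ is a square. Now expand along $U_{\alpha_3}$. The nonconstant terms vanish by lemma \ref{vanish}(1). What remains is the coefficient along $N$, which is $\cW\circ h_\beta(m)^{-1}$.
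\end{proof}

Let $\ell$ be a functional which transforms under $N(F_v)$ by $\psi(u_{\alpha_1}+u_{\alpha_2})$. Let $\cI_v(d,m)\ell$ be given by the integral \eqref{triple} over $F_v^3$, with $\ell$ in place of $\cW$. It is obtained from $\ell\circ h_\beta(m)^{-1}$ by restricting to $R$ and making three exchanges. Hence it is equivariant for $UN_H(F_v)$, and $\cI_v(d,m)$ is injective when $v$ is finite. The integral \eqref{triple} is obtained by applying all the $\cI_v(d,m)$ to $\cW$.

We record two identities. Suppose that $d=s^2$ in $F_v$. Moving $h_\beta(s)$ to the left gives
\begin{equation}\label{twist}
(\cI_v(d,m)\ell)\circ h_\beta(s)=\zeta\,|s|_v^{-4}\,\cI_v(1,m/s)\ell,\qquad\zeta\in\mu_4.
\end{equation}
Next let $a\in F_v^\times$, $t=h_{e_1}(a^2)$ and $z=(2,2,2)(a^2)$. Then $h_\beta(ma^4)^{-1}=z^{-1}t\,h_\beta(m)^{-1}$ and $\cW\circ z=|a|_v^{12}\cW$. Moving $t$ through the integral changes only the variable $y$, and gives a factor $|a|_v^{-4}$. Therefore
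\begin{equation}\label{scale}
\cI_v(d,ma^4)\cW=|a|_v^{-8}\,(\cI_v(d,m)\cW)\circ h_{e_1}(a^2).
\end{equation}

\section{The Unramified Computations}\label{s:local}

In this section $v\notin S$, and $\varpi$ is a uniformizer. Groups stand for their $F_v$-points, and we write $\psi$ for $\psi_v$.

\subsection{Tools}
Let $M$ be either $SL_2$ or a standard Levi subgroup with one simple root $\alpha$, and put $n=n_\alpha$. Let $V$ be a smooth representation of $\wt M$ which embeds in the representation induced from its Jacquet module. Assume that $h_\alpha(\varpi^n)$ acts on that module by $q^{1-n}$. Let $\xi\in V$ be spherical, with image $e$ in the Jacquet module.

\begin{lem}\label{rankone}
Let $\ell$ be a functional on $V$ which transforms under $x_\alpha(r)$ by $\psi(mr)$. Let $t\in\wt T$, $x=\varpi m\alpha(t)$ and $k=\val(x)-1$.
\begin{enumerate}
\item If $n\mid k+1$, then $\ell(t\xi)=0$.
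\item Let $k\ge0$ and $t^*=t\,h_\alpha(x^{-1}\varpi^{nr})$ with $r$ large. Then $\ell(t^*\xi)$ is a nonzero multiple of $\ell(t\xi)$, and the constant is independent of $\ell$.
\item Let $M=SL_2$, and suppose $h(a^2)$ acts on the Jacquet module by $\chi(a)|a|^{3/2}$. If $\val m=1$ and $\chi(m)\eta_v(m)=-1$, then $\ell(\xi)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
By exactness, $\ell$ extends to the induced representation. There it is a Jacquet integral followed by a linear form $L$ on the Jacquet module \cite[\S I.3]{KP}. Put $t'=w_\alpha(1)^{-1}tw_\alpha(1)$. Then $\ell(t\xi)=|\alpha(t)|L(t'j)$, where $j$ is the image of $\int x_{-\alpha}(b)\xi\,\psi(xb/\varpi)\,db$. If $k<0$ then $j=0$. If $k\ge0$, integrating over each shell with \eqref{iwasawa} gives
$$j=q^{\lfloor k/n\rfloor}e+q^k\,\Gamma(x)h_\alpha(x)e,\qquad\Gamma(x)=\sum_{u\in(\cO_v/\varpi)^\times}(-1/u,x)^Q\psi(u/\varpi).$$
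When $n\mid k+1$ we have $\Gamma(x)=-1$ and the two terms cancel. This proves (1). For (3) take $\varpi=m$ and $t=1$. Then $j=(1+\chi(m)\eta_v(m))e$.

For (2) we may assume $n\nmid k+1$. Write $j=q^{\lfloor k/n\rfloor}(1+X)e$, where $X$ is a multiple of $h_\alpha(x)$, and mark with a star the objects attached to $t^*$. We have $x^*=x^{-1}\varpi^{2nr}$, and
$$k+k^*=2nr-2,\qquad\lfloor k/n\rfloor+\lfloor k^*/n\rfloor=2r-1,\qquad\Gamma(x)\Gamma(x^*)=(-1,x)^Qq.$$
Also $h_\alpha(x)h_\alpha(x^*)$ acts by $(-1,x)^Qq^{2r(1-n)}$. Hence $XX^*=1$. The operator $(t^*)'$ is a nonzero multiple of $t'X$. So $(t^*)'j^*$ is a nonzero multiple of $t'X(1+X^*)e=t'(1+X)e$.
\end{proof}

We return to $\Theta_v$. The center of $\wt T$ corresponds to the lattice $Y_4=4\Z^3+\Z(2,2,2)$. Let $e\in J$ be the image of $\xi$. Then $J$ is the direct sum of the lines $\C te$, where $t$ lies over $y(\varpi)$ and $y$ runs over $Y/Y_4$.

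Let $I$ be a set of simple roots, and let $\psi_I(u)=\psi(\sum_{\alpha\in I}m_\alpha u_\alpha)$ with $m_\alpha\neq0$. Call $t$ {\sl admissible} if $m_\alpha\alpha(t)\in\cO_v$ for all $\alpha\in I$. Choose $y_0\in\Z^3$ with $\langle\alpha,y_0\rangle=\val(m_\alpha)+1$ for $\alpha\in I$.

\begin{lem}\label{relations}
Let $\ell\in\Hom_N(\Theta_v,\psi_I)$. There is a linear form $c$ on $J$ such that $\ell(t\xi)=c(te)$ for admissible $t$, and $c$ determines $\ell$. Write $c[y+y_0]=c(te)$, where $t$ is a fixed element over $y(\varpi)$. For $\alpha\in I$ and $\hat y\in Y+y_0$:
\begin{enumerate}
\item $c[\hat y]=0$ if $n_\alpha$ divides $\langle\alpha,\hat y\rangle$;
\item $c[s_\alpha\hat y]$ is a nonzero multiple of $c[\hat y]$, with a constant independent of $\ell$.
\end{enumerate}
The same holds for an unramified component of $\theta_\chi$ on $\wt{SL}_2$.
\end{lem}

\begin{proof}
Let $\cK_1$ be the pro-$p$ Iwahori subgroup. For the principal series induced from $J$, both the space of $\cK_1$-fixed vectors and the Jacquet module have dimension $|W|\dim J$, where $W$ is the Weyl group. By Jacquet's lemma the first maps onto the second, hence bijectively. So $\Theta_v^{\cK_1}\to J$ is injective.

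Let $z$ be a dominant central element of $\wt T$. The vector $\int_{N(\cO_v)}uz\xi\,du$ is fixed by $\cK_1$ and maps to $\omega(z)e$, so it equals $\omega(z)\xi$. Thus $\ell(tz\xi)=\omega(z)\ell(t\xi)$ for admissible $t$. This defines $c$. For the other $t$ we have $\ell(t\xi)=0$, so $c$ determines $\ell$ by the Iwasawa decomposition.

Fix $\alpha\in I$, and let $V$ be the Jacquet module of $\Theta_v$ for the Levi subgroup with simple root $\alpha$. It has no cuspidal subquotient, so it embeds in the representation induced from $J$. Choose $z\in T^\sharp$ with $\alpha(z)=1$ and $|\alpha'(z)|<1$ for the other simple roots $\alpha'$. It acts on $V$ by $\omega(z)$. Hence for each vector $\phi$ the sequence $\omega(z)^{-r}\ell(z^r\phi)$ is eventually constant. Its limit is a functional on $V$, whose value at $t\xi$ is $c(te)$ when $m_\alpha\alpha(t)\in\cO_v$. Now apply lemma \ref{rankone}.
\end{proof}

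\begin{lem}\label{vanish}
\begin{enumerate}
\item If $I$ contains $\alpha_2$ and $\alpha_3$, then $\Hom_N(\Theta_v,\psi_I)=0$.
\item No nonzero functional on $\Theta_v$ transforms under $RU_\beta$ by $\psi(mu_{\alpha_1}+u_{\alpha_2}+cu_\beta)$, where $m\ne0$ and $c$ is a nonzero square.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We use lemma \ref{relations}. If $\hat y_3$ is even, then $c[\hat y]=0$. If $\hat y_2$ is even, apply $s_{\alpha_2}$ to reduce to that case. If both are odd, then after applying $s_{\alpha_3}$ if necessary we have $4\mid\hat y_2-\hat y_3$, and again $c[\hat y]=0$.

(2) The restriction of the character to $U_{\alpha_2}U_{e_2}U_\beta$ corresponds to a split nondegenerate binary form. Conjugating by the group generated by $U_{\pm e_3}$, we may assume that the character is supported on $\alpha_1$ and $e_2$. Apply the Weyl element $(e_1,e_2,e_3)\mapsto(e_2,e_3,e_1)$. The roots become
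$$e_2\pm e_3,\quad e_2\pm e_1,\quad e_2,\quad e_3\pm e_1,\quad e_3,$$
and the character is supported on $\alpha_2$ and $\alpha_3$. Exchange $e_3-e_1$ for $e_1$, and then $e_2-e_1$ for $e_1-e_3$. The resulting group has all the positive roots except $\alpha_1$. If the twisted Jacquet module for this group were nonzero, it would have a nonzero quotient on which $U_{\alpha_1}$ acts by a character. This contradicts (1).
\end{proof}

\subsection{The local Fourier coefficient}
Suppose that $d$ is a square in $F_v$, so that $H_d=SL_2\times SL_2$. Let $D_v$ be the $\wt H_d$-submodule of $(\Theta_v)_{U,\psi_d}$ generated by the image of $\xi$.

\begin{prop}\label{jacquet}
There is a character $\chi_v$ with $\chi_v^2=1$, independent of $d$, such that the following holds for each of the two factors $\wt{SL}_2$. The element $h(a^2)$ acts on the Jacquet module of $D_v$ by $\chi_v(a)|a|^{3/2}$, and $D_v$ embeds in the representation induced from this Jacquet module.
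\end{prop}

\begin{proof}
Conjugating by $h_\beta(\sqrt d)\in\cK_v$, we may take $d=1$. Conjugating by $\gamma$, we pass to the data \eqref{standard}. We first study the functionals which are equivariant for $U'U_{e_1+e_2}U_{e_1-e_2}$.

Exchange $e_3-e_1$ for $e_1$, and then $e_3-e_2$ for $e_2$. The new group is $R_1U_{\alpha_1}$, where $R_1$ has the roots $e_j$ and $e_j+e_k$. The group $Z=U_{e_1-e_3}U_{\alpha_2}$ acts on the twisted Jacquet module for $R_1$, and we claim that it acts trivially. Its nontrivial characters are conjugate, under the group generated by $U_{\pm\alpha_1}$, to one supported on $\alpha_2$. Such a character cannot occur, by lemma \ref{vanish}(1). So our functionals correspond bijectively to $\Hom_N(\Theta_v,\psi_I)$, with $I=\{\alpha_3\}$ and $m_{\alpha_3}=1$.

Apply lemma \ref{relations} with $y_0=(0,0,1)$. The form $c$ is supported on the $y$ with $y_3$ even, and its values at $y$ and at $(y_1,y_2,-y_3-2)$ determine each other. Modulo $Y_4$, it is therefore determined by its values at the points $(y_1,y_2,0)$, taken modulo $(4,0,0)$, $(0,4,0)$ and $(2,2,0)$. There are four such points. Hence the twisted Jacquet module $J_H$ of $\Theta_v$ along $UN_H$ has dimension at most $4$, and it is generated by the image of $\xi$ under the torus $\wt T_H$ of $\wt H_1$.

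Irreducible genuine representations of $\wt T_H$ have dimension $4$. So $J_H$ is zero or irreducible, and the squares in $\wt T_H$ act by scalars. The two exchanges multiply the action of $t\in\wt T_H$ by $|e_1(t)e_2(t)|^{-1}$. Therefore $h_{e_1+e_2}(a^4)$ acts by $|a|^{11-8}=|a|^3$, and $h_{e_1}(a^2)$ acts by $|a|^{7-4}=|a|^3$. The latter element commutes with $\gamma$, and it is the product of the elements $h(a^2)$ of the two factors. So both of these act by $\chi_v(a)|a|^{3/2}$, with the same quadratic character $\chi_v$.

For either factor, the cuspidal part of $D_v$ is an $\wt H_1$-stable direct summand. Cuspidal representations have no spherical vectors \cite{Mc}, so this summand is zero. This gives the embedding. It also shows that the Jacquet module for one factor embeds in the representation of the other factor induced from $(D_v)_{N_H}$. Since $(D_v)_{N_H}\subset J_H$, the proposition follows.
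\end{proof}

\begin{lem}\label{constant}
There is a vector $\varphi\in\Theta^S$ such that $\cD_1\varphi$ has nonzero constant term along $N_H$. The characters $\chi_v$ are the local components of a Hecke character $\chi$, unramified outside $S$.
\end{lem}

\begin{proof}
Make the exchanges and expansions of the last proof globally. They show that the constant term is nonzero on $\Theta$, provided the coefficient along $N$ with character $\psi(u_{\alpha_3})$ is nonzero.

Consider the constant term of $\Theta$ for the Levi subgroup with simple root $\alpha_3$. It is nonzero. If it had no nontrivial Fourier coefficient along $U_{\alpha_3}$, it would be invariant under the group generated by $U_{\pm\alpha_3}(\A)$. This is impossible, since that group contains $-1\in\mu_4$. Conjugation by $h_{\alpha_2}(F^\times)$ moves the index of a nonzero coefficient to $1$.

Each $J_H$ is generated by the image of $\xi$, so we may take $\varphi\in\Theta^S$. In particular $J_H\neq0$ and $\chi_v$ is unramified. The constant term is invariant under $h(F^\times)$ in each factor, and it transforms under $h(a^2)$, $a\in F_v^\times$, by $\chi_v(a)|a|^{3/2}$. The last assertion follows by weak approximation.
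\end{proof}

Since $\cO$ is principal, $\chi$ is the character of $F(\sqrt\varepsilon)$ for some $\varepsilon\in\cO^\times$. Put $\kappa'=\varepsilon\kappa$.

\subsection{Main Local Result}
For a uniformizer $m$ put $G_j(m)=\sum_{u\in(\cO_v/\varpi)^\times}(u,m)^j\psi(u/m)$. Thus $G_2(m)=q^{1/2}\eta_v(m)$.

\begin{thm}\label{localthm}
Let $v\notin S$ be split or inert. Let $\ell$ be any functional on $\Theta_v$ which transforms under $N$ by $\psi(u_{\alpha_1}+u_{\alpha_2})$. If $\val m\in\{0,1\}$, then $(\cI_v(d,m)\ell)(\xi)=I_v(m)\ell(\xi)$, where
$$I_v(m)=\begin{cases}1,&\val m=0,\\[2pt]
q^{1/2}\leg{\kappa'}v_2G_1(m)\Big(1+\leg dv\eta_v(\kappa'm)\Big),&\val m=1.\end{cases}$$
\end{thm}

\begin{proof}
The integration over $y$ does not change the value at $\xi$. Put $\ell_m=\ell\circ h_\beta(m)^{-1}$ and
$$\Phi(a,b)=\ell_m(x_{-e_3}(a)x_{-\beta}(b)\xi).$$
We must compute $\int\Phi(a,b)\psi(-db)\,da\,db$. Inserting $x_{e_1+e_3}(r)$, $r\in\cO_v$, on the right multiplies $\Phi$ by $\psi(\pm mbr)$. So $\Phi$ vanishes unless $mb\in\cO_v$. Inserting $x_{e_2}(r)$ multiplies $\Phi(a,0)$ by $\psi(\pm2ar)$. So the region $b\in\cO_v$ contributes
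$$A(m)=\ell(h_\beta(m)^{-1}\xi).$$
This settles the case $\val m=0$.

Let $\val m=1$, and let $b=u/m$ with $u$ a unit. Apply \eqref{iwasawa} to $x_{-\beta}(b)$, and move $x_\beta(1/b)$ to the left. Its commutator with $x_{-e_3}(a)$ lies in $N$ and has $\alpha_2$-coordinate $\pm a^2/b$. Hence
$$\Phi(a,b)=\psi(\pm a^2/b)\,\ell_m\big(h_\beta(-1/b)x_{-e_3}(-a/b)\xi\big).$$
As before, this vanishes unless $a\in b\cO_v$. For such $a$ it equals $\psi(\pm a^2/b)(-1/u,m)\ell(\xi)$, by \eqref{iwasawa}. Since $-1$ is a square,
$$\int_{b\cO_v}\psi(\pm a^2/b)\,da=\sum_{r\bmod\varpi}\psi(ur^2/m)=(u,m)^2G_2(m).$$
Summing over $u$ against $\psi(-du/m)$, we find that the whole integral is
\begin{equation}\label{twoterms}
A(m)+\leg dvB(m),\qquad B(m)=G_2(m)G_1(m)\ell(\xi).
\end{equation}

Neither $A$ nor $B$ depends on $d$, so we may compare them by taking $d=1$. The functional $\cI_v(1,m)\ell$ gives a Whittaker functional on $D_v$, of index $\kappa m$ in the first factor. We have $\chi_v(\kappa m)\eta_v(\kappa m)=\eta_v(\kappa'm)$. By proposition \ref{jacquet} and lemma \ref{rankone}(3), it follows that
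$$A(m)+B(m)=0\quad\text{if }\eta_v(\kappa'm)=-1.$$
For a unit $u$, the relations in $\wt T$ give $A(um)=(u,m)A(m)$. A change of variables gives $B(um)=(u,m)^3B(m)$ and $\eta_v(\kappa'um)=(u,m)^2\eta_v(\kappa'm)$. Therefore $A(m)=\eta_v(\kappa'm)B(m)$ for every uniformizer $m$. Substitute this in \eqref{twoterms}, and use $\eta_v(m)\eta_v(\kappa'm)=\leg{\kappa'}v_2$.
\end{proof}

We can now apply theorem \ref{localthm} at one place after another, keeping the other components of the vector fixed. For $\varphi\in\Theta^S$ and squarefree $m\in\cO$, theorem \ref{unfold} becomes
\begin{equation}\label{euler}
W_{\kappa m/\delta}(\cD_d\varphi)=I(m)\Lambda_{d,m}(\varphi),\qquad I(m)=\prod_{v\mid m}I_v(m),\quad\Lambda_{d,m}=\Big(\prod_{v\in S}\cI_v(d,m)\Big)\cW.
\end{equation}

\section{The Image of the Fourier Coefficient}\label{s:image}

Put $\chi_K=\chi\circ N_{K/F}$, and let $\theta=\theta_{\chi_K}$. When $d=1$ this means $\theta_\chi\otimes\theta_\chi$. A vector is called {\sl finite} if it is finite under a fixed maximal compact subgroup of $\wt{SL}_2(K_S)$.

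\begin{thm}\label{image}
Every finite vector of $\theta$ which is spherical outside $S$ is of the form $\cD_d\varphi$ with $\varphi\in\Theta^S$.
\end{thm}

\subsection{Cusp forms}
There are cuspidal representations which agree with $\theta$ at almost all places \cite{Fl}. We separate them from $\theta$ by their central characters. The next lemma is close to results of \cite{Fl}. We include a proof because we have information only at the split places.

\begin{lem}\label{nocusp}
Let $k$ be $F$ or the field $K$, and let $\chi'$ be a Hecke character of $k$ with $\chi'^2=1$, unramified outside $S$. Let $\Sigma$ be the set of places of $k$ outside $S$ which have degree one over $F$. There is no cuspidal representation $\pi$ of $\wt{SL}_2(\A_k)$, unramified outside $S$, such that $\pi_w\cong\theta_{\chi',w}$ for all $w\in\Sigma$ and $h(-1)_w$ acts by $\chi'_w(i)$ for all $w$.
\end{lem}

\begin{proof}
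Suppose that $\pi$ exists. We extend it to $GL_2$, in the manner of \cite{LL}. Work in the fourfold cover of $SL_3$, with simple roots $\alpha,\alpha'$. Let $M\cong GL_2$ be the Levi subgroup with root $\alpha$, and put $z(a)=h_\alpha(a^2)h_{\alpha'}(a^4)$. This element commutes with $\wt{SL}_2$, and it lies over the scalar $a^2$. The group $M_0=z(\A_k^\times)\wt{SL}_2(\A_k)$ is the inverse image of the elements whose determinant is a fourth power.

Take $\phi\ne0$ in $\pi$, spherical outside $S$, and put
$$\phi_1(z(a)g)=\chi'(a)\phi(g).$$
The two factors of $M_0$ meet in the elements $z(a)=h_\alpha(a^2)$ with $a^4=1$. So $\phi_1$ is well defined, by the assumption on the elements $h(-1)_w$. It is left invariant under $M(k)\cap M_0$.

Let $\cK'$ be a compact open subgroup of the finite adelic points of $M$, maximal outside $S$ and small at $S$. By \eqref{kummer}, $M(k)\cap M_0\cK'\subset M_0$. Hence $\phi_1$ extends to a function on $M(k)M_0\cK'$ which is left $M(k)$-invariant and right $\cK'$-invariant. Extended by zero, it is a cusp form on $\wt M(\A_k)$. Some irreducible component $\Pi$ of this form, when restricted to $M_0$, pairs nontrivially with $\phi_1$. The representation $\Pi$ is unitary, cuspidal, and unramified outside $S$.

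We have $h_{\alpha'}(a^4)=z(a)h_\alpha(a^2)^{-1}$. So for $w\in\Sigma$ the Satake character of $\Pi_w$ takes the values $|a|^{1/2}$ and $|a|^{-1/2}$ on $h_{\alpha'}(a^4)$ and $h_{\alpha+\alpha'}(a^4)$. At the other places $w$ outside $S$, the two corresponding exponents are at most $\frac12$ in absolute value, since $\pi_w$ is unitary. Indeed, beyond the theta point the principal series is irreducible, so its Hermitian form has constant signature, and for large exponents its matrix coefficients are unbounded.

Induce $\Pi$ to $\wt{SL}_3$, twisted by the real character whose value on $h_{\alpha'}(a^4)$ is $|a|^x$. We apply the Gindikin--Karpelevich formula \cite{KP,Ga2} to the intertwining operator. The places in $\Sigma$ contribute
$$\frac{\zeta_\Sigma(x-\frac12)}{\zeta_\Sigma(x+\frac32)},\qquad\zeta_\Sigma(x)=\prod_{w\in\Sigma}(1-q_w^{-x})^{-1},$$
which has a pole at $x=\frac32$. The remaining places outside $S$ have degree two, so their product converges absolutely and is nonzero near $x=\frac32$. At $S$, choose sections supported on the big cell whose intertwining integrals are nonzero and independent of $x$. Thus the global operator has a pole at $x=\frac32$.

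On the other hand, this maximal parabolic subgroup is not conjugate to its opposite. So the operator is holomorphic for $\operatorname{Re}x>0$ by \cite[IV.3.12]{MW}, which applies to covers. This is a contradiction.
\end{proof}

Let $v\in S$ be split in $K$, and let $P_v$ be the projection onto the vectors of $\Theta$ on which $h(-1)_w$ acts by $\chi_v(i)$ for both places $w$ above $v$. Let $P^{(d)}$ be the product of these projections.

If $v$ is not split, no projection is needed. In that case $h(-1)_w=h_{e_1}(i^2)$ lies in $T^\sharp$ and is central in $\wt G$. So it acts on $\Theta$ by $1$, and also $\chi_{K,w}(i)=\chi_v(-1)=1$.

\begin{prop}\label{intheta}
If $\varphi\in P^{(d)}\Theta^S$ is finite, then $\cD_d\varphi\in\theta$.
\end{prop}

\begin{proof}
First let $K$ be a field, and put $\phi=\cD_d\varphi$. By proposition \ref{jacquet}, the constant term of $\phi$ transforms under $h(a^2)$ by $\chi_K(a)|a|_K^{3/2}$, for $a\in K_w^\times$ and $w\in\Sigma$. Together with $K^\times$, these groups generate a dense subgroup of $\A_K^\times$. So the same holds for every idele $a$. Thus the constant term is $O(|t|_K^{3/4})$ at $h(t)$, whereas the square root of the modular character is $|t|_K$. It follows that $\phi$ is square integrable.

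By proposition \ref{jacquet} again, at each $w\in\Sigma$ the function $\phi$ is a Hecke eigenfunction with the eigenvalues of $\theta_w$. These are not tempered, so $\phi$ has no component in the continuous spectrum. By the choice of $P^{(d)}$ and lemma \ref{nocusp}, it has no cuspidal component. A residual representation $\theta_{\chi'}$ with these eigenvalues has $\chi'_w=\chi_{K,w}$ for all $w\in\Sigma$, and hence $\chi'=\chi_K$.

If $d=1$, apply this argument in each variable with the other one fixed. Since $\varphi$ is finite, the resulting functions of one variable lie in a fixed finite dimensional subspace of $\theta_\chi$. So $\phi\in\theta_\chi\otimes\theta_\chi$.
\end{proof}

\subsection{Proof of theorem \ref{image}}
The functions given by proposition \ref{intheta} form a module for the Hecke algebra of $\wt{SL}_2(K_S)$. Since $\theta$ is irreducible, it suffices to show that $\cD_d$ is not zero on $P^{(d)}\Theta^S$.

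For $d=1$, take $\varphi$ as in lemma \ref{constant}. The constant term of $\cD_1\varphi$ already transforms under each $h(-1)_w$ by $\chi_v(i)$. So applying $P^{(1)}$ does not change it, and the theorem holds for $d=1$.

When $K$ is a field, we transfer the nonvanishing from $d=1$ by means of the Whittaker coefficients. The representation $\theta_\chi$ has a nonzero Whittaker coefficient $W_\nu$. Conjugating by $h(F^\times)$, we may take $\nu\in\cO$ squarefree. Then $W_\nu$ is nonzero on a vector which is spherical outside $S$. Indeed, for $\wt{SL}_2$ the Jacquet module has basis $e$, $h(\varpi)e$. By lemma \ref{relations}, $c(h(\varpi)e)$ is a multiple of $c(e)$ if $\val\nu=0$, and is zero if $\val\nu=1$.

The same holds for $W_{-\nu}$, by conjugation with $h(i)$. Put $m'=\nu/\kappa$. The case $d=1$ of the theorem and \eqref{euler} show that $\Lambda_{1,m'}$ is nonzero on $P^{(1)}\Theta^S$.

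At each split place $v\in S$ fix a square root $s_v$ of $d$. Let $m\in F^\times$ satisfy
\begin{equation}\label{class}
m\in s_vm'F_v^{\times4}\quad\text{for all split }v\in S.
\end{equation}
We claim that $\Lambda_{d,m}$ is nonzero on $P^{(d)}\Theta^S$. At a split place, $h_\beta(s_v)$ conjugates the projection $P_v$ for $H_1$ to the one for $H_d$, and $h_{e_1}(a^2)$ commutes with both. So by \eqref{twist} and \eqref{scale}, the functional $\big(\prod_{v\text{ split}}\cI_v(d,m)\big)\cW$ is nonzero on $P^{(d)}\Theta^S$. The other places of $S$ are finite, so the operators $\cI_v(d,m)$ there are injective. The claim follows.

By \eqref{kummer}, some $v\in S$ is not split. We may therefore choose a class in $F_S^\times/F_S^{\times4}$ which satisfies \eqref{class} and on which $(d,\cdot)_S^2=-1$. By Dirichlet's theorem, this class contains a prime element $m$ of $\cO$. By reciprocity $m$ is inert in $K$, so $I(m)\ne0$. Now \eqref{euler} shows that $\cD_d$ is nonzero on $P^{(d)}\Theta^S$. \qed

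\section{Calculation of the Residues}\label{s:res}

In this section $K$ is a field, and we prove theorem \ref{main}.

\subsection{Whittaker coefficients and residues}
Let $f$ be a flat section for $\chi_K$ which is finite and spherical outside $S$, and let $0\ne\nu\in\cO_K$. Put $w_0=w(1)^{-1}$. Unfold $W_\nu(E(f))$, and apply \eqref{iwasawa} at the places outside $S$. Writing $h_S(c)$ for the component of $h(c)$ at $S$, we obtain, up to a fixed normalization of measures,
$$W_\nu(E(f))=\sum_cg_K(\nu,c)\Psi_{f,\nu}(c)|c|_K^{-s},$$
$$\Psi_{f,\nu}(c)=(-1,c)_S|c|_K^s\int_{K_S}f(h_S(c)^{-1}w_0x(r))\psi_K(-\nu r)\,dr.$$
The integral converges for $\operatorname{Re}s>1$, and the invariance properties of $f$ show that $\Psi_{f,\nu}\in\cM_{\chi_K}$.

At $s=5/4$ every element of $\cM_{\chi_K}$ arises in this way. This is clear for smooth sections supported on the big cell, and finite sections are dense among the smooth ones. Thus each of our Dirichlet series has at most a simple pole at $5/4$, and
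$$W_\nu(\Res E(f))=\rho(\nu,\Psi_{f,\nu}).$$
Let $a\in F_S^\times$, so that $\chi_K(a)=1$ and $|a|_K=|a|^2$. A change of variables at $s=5/4$ gives
\begin{equation}\label{psiscale}
\Psi_{h(a^2)f,\nu}=|a|_K^{3/2}\Psi_{f,\nu a^4}=|a|^3\Psi_{f,\nu a^4}.
\end{equation}

\subsection{Final calculation}
Fix $\Psi'\in\cM_{\chi_K}$, and a squarefree $m_0\in\cO$ in a given class of $F_S^\times/F_S^{\times4}$. Choose $f$ with $\Psi_{f,\kappa m_0/\delta}=\Psi'$. By theorem \ref{image} there is a vector $\varphi\in\Theta^S$ with $\cD_d\varphi=\Res E(f)$.

Let $m$ be any squarefree element of the same class, and write $m_0=ma^4$ with $a\in F_S^\times$. Apply \eqref{euler} to the translate $h_{e_1}(a^2)\varphi$. By \eqref{psiscale} and \eqref{scale},
$$|a|^3\rho(\kappa m/\delta,\Psi')=I(m)\Lambda_{d,m}(h_{e_1}(a^2)\varphi)=I(m)|a|^8\Lambda_{d,m_0}(\varphi).$$
Since $|a|^4=|m_0|/|m|$, we conclude that
\begin{equation}\label{almost}
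\rho(\kappa m/\delta,\Psi')=\lambda_0\,|m|^{-5/4}I(m),
\end{equation}
where $\lambda_0=|m_0|^{5/4}\Lambda_{d,m_0}(\varphi)$ does not depend on $m$ within its class.

By the Chinese remainder theorem, $\prod_{v\mid m}G_1(m)=\leg{-1}m\overline{g(1,m)}$. Hence theorem \ref{localthm} gives
$$I(m)=|m|^{1/2}\leg{\kappa'}m_2\leg{-1}m\,\overline{g(1,m)}\prod_{v\mid m}\Big(1+\leg dv\eta_v(\kappa'm)\Big).$$

The map $\Psi\mapsto\Psi'=(\cdot,\varepsilon)_S\Psi$ is a bijection from $\cM_1$ to $\cM_{\chi_K}$. Since $g_K(\varepsilon\nu,c)=(c,\varepsilon)_S\,g_K(\nu,c)$, we have $\rho(\nu,\Psi')=\rho(\varepsilon\nu,\Psi)$. So the left side of \eqref{almost} is $\rho(\kappa'm/\delta,\Psi)$. Now replace $m$ by $m/\kappa'$. This changes $g(1,m)$ by the residue symbol of a unit. By reciprocity, the residue symbol of a fixed unit modulo $m$ depends only on the class of $m$ in $F_S^\times/F_S^{\times4}$. Absorbing these symbols into $\lambda_0$, we obtain \eqref{formula}.

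It remains to prove the assertions on nonvanishing. In the proof of theorem \ref{image} we showed that $W_{\kappa m/\delta}$ is nonzero on the vectors of $\theta$ which are spherical outside $S$, whenever $m$ is squarefree, satisfies \eqref{class}, and has $I(m)\ne0$. For such $m$ there is therefore some $\Psi$ with $\rho(\kappa'm/\delta,\Psi)\ne0$. We found an inert prime with these properties.

Finally, suppose that no finite place of $S$ splits in $K$. All archimedean places of $F$ are complex, so condition \eqref{class} then holds for every $m$. This completes the proof of theorem \ref{main}. \qed

\end{document}
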